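\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfe}{\mathsf e}
\newcommand{\sfn}{\mathsf n}
\newcommand{\en}[1]{\|#1\|_{\mathcal E}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sch}{Sch}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
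\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Quantum Diffusion at All Time Scales\\ for Random Band Matrices in Dimensions $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be a Hermitian or symmetric random band matrix on $\Z^d$, $d\ge3$, with band width $W$ and independent bounded entries. Erd\H os and Knowles proved that for $t\ll W^{d/3}$ the quantum evolution generated by $H$ is described by an explicit mixture of heat kernels. We prove that the same limit holds whenever $W$ and $t$ tend to infinity, with no relation between them. In particular, $t$ may be sent to infinity first. Random signs and random phases are both covered.
\end{abstract}

\section{Introduction}

A random band matrix describes a particle on $\Z^d$ that hops, with independent random amplitudes, to the sites within a distance $W$. Without interference it would diffuse and travel a distance $W\sqrt t$ in time $t$. Interference is expected to stop this motion eventually if $d\le2$, and never to stop it if $d\ge3$ and $W$ is large.

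Erd\H os and Knowles \cite{EK1} proved diffusion for $t\ll W^{d/3}$ when the entries are random signs or phases, and extended this to general laws in \cite{EK2}. Most later work concerns the resolvent, whose diffusion profile was identified in \cite{EKYY}. For $d=1$ the profile is known for $W\ge N^{1/2+c}$, where $N$ is the size of the system \cite{YY,ER}. For Gaussian entries it is known for $W\ge N^c$ in high dimensions \cite{YYY}, in $d=2$ \cite{DYYY2} and in all $d\ge3$ \cite{DYYY3}. This corresponds to times polynomial in $W$. For Gaussian block matrices in $d=2$, Lai and Yang \cite{LY} reach $W\ge(\log N)^{2+c}$, that is, stretched exponential times. In all these results the time scale is bounded in terms of $W$.

For the Anderson model with uniformly distributed potential, a preprint of OpenAI \cite{OAI} obtains an interval of absolutely continuous spectrum at fixed weak disorder in $d\ge3$. Building on it, Gao \cite{Gao} proposes a proof of diffusion in $d=3$ for energies in that interval.

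This paper removes the restriction on time from the main theorem of \cite{EK1} in every dimension $d\ge3$. The initial state is a point source without energy filter, time is not averaged, and the law of the entries may be discrete. We obtain nothing new for $d\le2$, where localization (see \cite{Sch} for $d=1$) is expected to make such a statement false. Our error tends to zero as $W\to\infty$, uniformly in time. We do not claim an exact limit law at fixed $W$.

The proof is self-contained apart from standard tools, but several of its ideas are borrowed. From \cite{OAI} we take the plan of revealing the disorder gradually while controlling three objects: the entrywise square of the resolvent, the fourth moments of its rows, and the Laplacian given by the Ward identity. Related controls appear in \cite{BDH}. The repair of exceptional regions by regularized projection weights and a negative drift (Section \ref{sec:defects}) also follows an idea of \cite{OAI}. We use no result of \cite{OAI} or \cite{Gao}. Our self-energy is the coherent potential of Soven \cite{Sov}. The comparison of Laplacians by a matrix martingale is modelled on Kyng and Sachdeva \cite{KS}. The first scale uses the characteristic flow of \cite{SW,YY}, and the induction is a multiscale analysis in the sense of \cite{FS}.

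\section{The Setup}

Fix $d\ge3$ and a bounded complex random variable $\xi$ with $\E\xi=0$ and $\E|\xi|^2=1$, such that $\xi$ and $\bar\xi$ have the same law. An \emph{edge} is a pair $e=\{x,y\}\subset\Z^d$ with $1\le|x-y|\le W$. Let $M\asymp W^d$ be the number of edges at a site, and $\lambda=M^{-1/2}$. We set
\[
H=\sum_eV_e,\qquad V_e=\lambda\begin{pmatrix}0&\xi_e\\ \bar\xi_e&0\end{pmatrix},
\]
with independent copies $\xi_e$ of $\xi$. A $2\times2$ matrix $Z$ attached to $e$ is identified with $P_e^*ZP_e$, where $P_e$ is the restriction to the two sites of $e$. The same definition applies on the torus of side $N$, and $N=\infty$ stands for $\Z^d$.

The two models of \cite{EK1} arise when $\xi$ is uniform on $\{\pm1\}$ or on the unit circle. Their normalization $(M-1)^{-1/2}$ only rescales time by $1+o(1)$.

\section{Scaling and results}

Let $\varrho(t,x)=\E|\langle\delta_x,e^{-\ii tH/2}\delta_0\rangle|^2$. The limiting density found in \cite{EK1} is
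\[
\mathcal L(T,X)=\int_0^1\dd u\,\frac4\pi\frac{u^2}{\sqrt{1-u^2}}\Big(\frac{d+2}{2\pi uT}\Big)^{d/2}\exp\Big(-\frac{(d+2)|X|^2}{2uT}\Big),\qquad \mathcal L(0,\cdot)=\delta_0.
\]

\begin{theorem}[Quantum diffusion]\label{thm:main}
Let $d\ge3$, $T_0>0$ and $\varphi\in C_b(\R^d)$. Then
\[
\lim_{\min(W,\tau)\to\infty}\ \sum_x\varrho(\tau T,x)\,\varphi\Big(\frac x{W\sqrt\tau}\Big)=\int\dd X\,\mathcal L(T,X)\varphi(X),
\]
uniformly in $0\le T\le T_0$ and $W^d\tau\le N\le\infty$.
\end{theorem}

Theorem 3.1 of \cite{EK1} treats $\tau=W^{d\kappa}$ with $\kappa<1/3$. In that range it allows smaller tori than we do.

As in \cite{EK1}, let $\mathfrak A_{\eps,\ell}$ be the set of vectors $\psi$ of an orthonormal eigenbasis of $H$ with $\sum_x|\psi(x)|\,\|\mathbf 1(|\cdot-x|\ge\ell)\psi\|<\eps$. The delocalization theorem of \cite{EK1} now holds at every length.

\begin{corollary}[Delocalization]\label{cor:deloc}
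Let $d\ge3$ and $\eps>0$. Then $\limsup_{W\to\infty}N^{-d}\,\E|\mathfrak A_{\eps,\ell}|\le2\sqrt\eps$, uniformly in $\ell\ge W$ and $W^d\ell^2\le N<\infty$.
\end{corollary}

Both results follow from a statement on the resolvent. Let $m(z)$ be the Stieltjes transform of the semicircle law, so that $m^2+zm+1=0$.

\begin{proposition}\label{prop:res}
Let $N=\infty$, $\vartheta\in\R^d\setminus\{0\}$ and $\mathfrak d=(1+|\vartheta|^2/(2d+4))^{-1}$. If $W\to\infty$ and $\rho_*\to0$ in any manner, then
\[
\rho_*\sum_x\E\big|(H-E-\rho_*m(E))^{-1}_{x0}\big|^2\cos(\sqrt{\rho_*}\,\vartheta\cdot x/W)\longrightarrow\mathfrak d
\]
in Lebesgue measure on $E\in(-2,2)$.
\end{proposition}

\section{Main ideas of the proof}

We replace the entries on a sparse set of \emph{open} edges by absorbing self-energies. The scattering matrix between the open edges is unitary, so its squared entries form an electrical network. \emph{Closing} an edge restores its true value. With the right self-energy, this acts on the network as the elimination of one vertex, up to a martingale increment. For $d\ge3$ these increments are small (Section \ref{sec:round}).

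Section \ref{sec:step} shows that if the network is close to a homogeneous conductor in most cells, then the same holds at a much lower density of open edges. The edges near exceptional cells are left open until these cells look like points, and are then closed at a small cost. Thus the probability of an exceptional cell improves with the scale, and the induction never stops. Section \ref{sec:end} converts sparse absorption into an imaginary part of the energy.

\medskip\noindent\textbf{Conventions.}
We fix $\theta>0$, take $|E|\le2-\theta$, and write $m=m(E)$. Constants depend only on $d$, $\theta$, the law of $\xi$ and the exponent $c_0$ of Lemma \ref{lem:flow}, and $W$ is large. From now on lengths are measured in units of $W$. The position of an edge is its midpoint $x_e$. For matrices, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|$ the operator norm.

At each scale there is a large parameter $\Lambda$, and all matrices have dimension at most $e^{\Lambda/100}$. We write $a\prec b$ for $a\le\Lambda^Cb$. A quantity is \emph{negligible} if it is $O(e^{-c\Lambda^2})$. An event has \emph{overwhelming probability} if it fails with probability $O(e^{-c\Lambda^3})$. There are also small parameters $\kappa$ and $\eps=\kappa^{10}$, with
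\begin{equation}\label{small}
\log\Lambda=o(\log\kappa^{-1})\quad\text{as }W\to\infty,\text{ uniformly in the scale.}
\end{equation}

We use the matrix Freedman inequality \cite{Tro} in the following form, obtained by discretizing time. Suppose that during a unit of time a matrix process jumps by $X_e$ at rate $r_e$. Suppose that, up to a stopping time and conditionally on the past,
\begin{equation}\label{freed}
\|X_e\|\le a,\qquad\Big\|\sum_er_e\E X_e^*X_e\Big\|+\Big\|\sum_er_e\E X_eX_e^*\Big\|\le a^2.
\end{equation}
Then, with overwhelming probability, the stopped process minus the integral of its drift $\sum_er_e\E X_e$ moves by $\prec a$. The same bound holds for independent sums.

Finally, let $\cB$ be a bounded coercive bilinear form on a Hilbert space of functions on a finite set. Its Schur complement $\Sch_\cV\cB$ onto a subset $\cV$ is bounded and coercive for the quotient norm, and is Lipschitz in $\cB$. Moreover,
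\begin{equation}\label{schur}
(\Sch_\cV\cB)(f|_\cV,h|_\cV)=\cB(f,h)+O\big(\|\cB(f,\cdot)\|\,\|\cB(\cdot,h)\|\big),
\end{equation}
where the two functionals are restricted to functions vanishing on $\cV$.

\section{Open edges}

\subsection{The scattering matrix}

Let $\mathbb H$ be the set of $2\times2$ matrices with positive definite imaginary part. For $\sfc\in\mathbb H$ put
\[
g(\sfc)=\E(\sfc^{-1}+V_e)^{-1},\qquad\Sigma(\sfc)=\sfc^{-1}-g(\sfc)^{-1}.
\]
Near $m$ we have $\Sigma(\sfc)=\E V_e\sfc V_e+O(\lambda^3)=\lambda^2(m+O(|\sfc-m|+\lambda))$. Jensen's inequality gives $\im g\ge g\,\im(-\sfc^{-1})\,g^*$, which says that $\im\Sigma\ge0$. By the minimum principle, $\Sigma$ maps $\mathbb H$ into $\mathbb H$.

A \emph{configuration} in a cube $Q$ is a set $\cU$ of open edges, with \emph{fields} $\sfc_e$, $e\in\cU$, in a small neighbourhood of $m$. Only edges contained in $Q$ are used. With $\Sigma_e=\Sigma(\sfc_e)$ and $\Gamma_e=\im\Sigma_e\asymp\lambda^2$, define
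\[
K=\sum_{e\notin\cU}V_e-\sum_{e\in\cU}\Sigma_e-E,\quad G=K^{-1},\quad B=(P_e^*\Gamma_e^{1/2})_{e\in\cU},\quad S=1+2\ii B^*GB.
\]
Since $K^*-K=2\ii BB^*$, the matrix $S$ is unitary. For edges $a,b$ we write $G_{ab}=P_aGP_b^*$. Closing $e$ replaces $G$ and $S$ by
\begin{equation}\label{close}
G-GtG,\quad S_{\circ\circ}+S_{\circ e}qS_{e\circ},\qquad t=\big((V_e+\Sigma_e)^{-1}+G_{ee}\big)^{-1},\quad q=\tfrac\ii2\Gamma_e^{-1/2}t\,\Gamma_e^{-1/2}.
\end{equation}
Here $\circ$ stands for the other open edges. The same formulas describe the closing of a set of edges. The matrix $q^{-1}+S_{ee}$ is unitary, and therefore
\begin{equation}\label{optical}
q(1-S_{ee}S_{ee}^*)q^*=1+2\re(qS_{ee}),\qquad q^*(1-S_{ee}^*S_{ee})q=1+2\re(S_{ee}q).
\end{equation}

We operate on a subset $\cA\subset\cU$ of \emph{active} edges, and call the others \emph{frozen}. The cavity field $\mathsf C_e=(G_{ee}^{-1}+\Sigma_e)^{-1}$ is the block at $e$ of $(K+\Sigma_e)^{-1}$. The \emph{mismatch} $\delta=\max_{e\in\cA}|\mathsf C_e-\sfc_e|$ will always be small. Before closing, $G_{ee}=(\mathsf C_e^{-1}-\Sigma(\sfc_e))^{-1}$. Its mean after closing is $(\mathsf C_e^{-1}-\Sigma(\mathsf C_e))^{-1}$. Hence, for active $e$,
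\begin{equation}\label{tq}
|t|\le C\lambda,\qquad|q|\le C/\lambda,\qquad|\E t|\le C\lambda^2\delta,\qquad|\E q|\le C\delta.
\end{equation}

For families indexed by $\cA$ put $\|v\|_p^p=\lambda^2\sum_a|v_a|^p$. Let $\gamma_{ab}=|G_{ab}|$ for $a\ne b$, and $\gamma_{aa}=0$. Unitarity gives
\begin{equation}\label{ward}
\|(\lambda^2G_{ab})_{a,b}\|\le C,\qquad|(S-1)_{a\cdot}|+|(S-1)_{\cdot a}|\le C\lambda,\qquad\|\gamma_{a\cdot}\|_2+\|\gamma_{\cdot a}\|_2\le C\qquad(a\in\cA).
\end{equation}
Consequently, if $|Z_e|\le\lambda^2\alpha$ for all $e$, then
\begin{equation}\label{rows}
\text{the rows and columns of }\Big(\sum_{e\in\cA}G_{ae}Z_eG_{eb}\Big)_{a,b\in\cA}\text{ have }\|\cdot\|_p\le C\alpha\text{ for }p=2,4,\infty.
\end{equation}
This remains true if the terms $e\in\{a,b\}$ are omitted.

We follow three objects. The first is $Y=\max_{a\in\cA}\max(\|\gamma_{a\cdot}\|_4^4,\|\gamma_{\cdot a}\|_4^4)$. The second is the operator
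\[
(\cK h)_a=\lambda^2\sum_{b\in\cA\setminus\{a\}}G_{ab}h_bG_{ba}\qquad\text{on }\ell^2(\cA;\mathbb C^{2\times2}).
\]
By Schur's test, it changes by $O(\alpha)$ if the rows and columns of $(G_{ab})$ change by $\alpha$ in $\|\cdot\|_2$. The third acts on \emph{functions}, by which we mean block diagonal matrices $h=(h_e)_{e\in\cU}$ with Hermitian blocks. It is the form
\begin{equation}\label{form}
\cD(f,h)=\tr(fh-fShS^*)=4\im\tr(BhfB^*G)-4\tr(BfB^*\,G\,BhB^*\,G^*).
\end{equation}
We identify forms with operators through $\langle f,h\rangle=\tr fh$. By unitarity, $\cD$ annihilates constants on both sides.

\subsection{The reference network}

Let $D\ge1$ and $\sigma\asymp M$. For $v\in\dot H^1(\R^d)$ let $(Jv)_e$ be the mean of $v$ over the ball $B(x_e,D)$, times the identity. Put $A_eZ=Z-s_eZs_e^*$, where $s_e=1+2\ii\Gamma_e^{1/2}g(\sfc_e)\Gamma_e^{1/2}$. Then $A_e=\cD_{ee}+O(\lambda^2\delta)$ on $\cA$, and
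\[
A_e=\mu\big(1+O(|\sfc_e-m|+\lambda)\big),\qquad\mu=4\lambda^2(\im m)^2.
\]
The reference form and the energy norm are
\begin{gather}
\cD^\sigma=\big(A^{-1}+J(-\sigma\Delta)^{-1}J^*\big)^{-1}=A-AJ(-\sigma\Delta+J^*AJ)^{-1}J^*A,\label{ref}\\
\en h^2=\min_v\Big(\lambda^2|h-Jv|^2+M\int|\nabla v|^2\Big).\notag
\end{gather}
Thus $\cD^\sigma h=A(h-Jv)$, where the \emph{potential} $v$ of $h$ solves $-\sigma\Delta v=J^*A(h-Jv)$. The form $\cD^\sigma$ is bounded and coercive for $\en\cdot$. Its Schur complement onto a subset is the reference form of that subset, and the quotient norm is the corresponding energy norm.

Unless stated otherwise, forms are restricted to functions supported on $\cA$. We write $\en\cdot$ also for the norm of a form, and $\|\cdot\|_*$ for the dual norm. Let $\beta=1/(M\max(D,D_\cA))$, where $D_\cA$ is the least distance between two active edges. Since $d\ge3$, the entries of $J(-\sigma\Delta)^{-1}J^*$ on $\cA$ are $O(1/(MD))$ on the diagonal and $O(\beta)$ off it. This gives the first of the following bounds, and the second follows by duality for all $\ell_a\ge0$:
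\begin{equation}\label{hardy}
\|j\|_*^2\le CM\sum_a|j_a|^2+C\beta\Big(\sum_a|j_a|\Big)^2,\qquad\sum_a\ell_a|h_a|^2\le C\Big(M\max_a\ell_a+\beta\sum_a\ell_a\Big)\en h^2.
\end{equation}

A configuration is \emph{regular} if the following hold.
\begin{itemize}
\item $1/(MD)\le\eps^3$. Either the active edges are disjoint, or $D=1$ and each site lies in at most $\eps^2M$ of them.
\item $\delta\prec\eps$, and $\gamma_{ab}\prec\eps$ for disjoint $a,b\in\cA$.
\item $\|\cK\|\prec\kappa$ and $\en{\cD-\cD^\sigma}\prec\kappa$.
\end{itemize}
By \eqref{ward}, regularity implies $Y\prec\eps^2$. During a sequence of operations we do not update $\cD^\sigma$ or $\en\cdot$, except that closed active edges are removed from them.

An operation \emph{costs} $\alpha$ if, on the remaining active edges, $\cK$ changes by at most $\alpha$ and the new $\cD$ differs from the Schur complement of the old one by a form $X$ with $\en X\le\alpha$. Taking Schur complements commutes with adding forms on the remaining edges. So after several operations
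\begin{equation}\label{add}
\cD_{\rm new}=\Sch\Big(\cD_{\rm old}+\sum X\Big).
\end{equation}
Thus costs add up, and a total cost $O(\kappa)$ preserves the last condition of regularity.

Write $h_e^0=\frac12\tr h_e$, $h^\perp=h-h^0$, and $\tilde h=h-h_e^0$ when $e$ is given. Define the local energy
\[
\sfe_e(h)=\lambda^2|h_e^\perp|^2+|(S-1)_{e\cdot}\tilde h|^2+|\tilde h(S-1)_{\cdot e}|^2.
\]
Since $|[S,h^0]|^2=2\cD(h^0,h^0)$, regularity and \eqref{ward} give
\begin{equation}\label{local}
\sum_{e\in\cA}\sfe_e(h)\le C\cD(h^0,h^0)+C\lambda^2|h^\perp|^2\le C\en h^2.
\end{equation}

\begin{lemma}\label{lem:reset}
Consider a regular configuration.
\begin{enumerate}
\item[(i)] Changing the active fields by at most $\alpha\le\kappa$ costs $C\alpha$. It changes the rows and columns of $(G_{ab})$ by $C\alpha$ in $\|\cdot\|_p$, $p=2,4,\infty$.
\item[(ii)] There is a change of size at most $C\Lambda\delta$, called the \emph{reset}, after which the mismatch is zero.
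\end{enumerate}
\end{lemma}

\begin{proof}
(i) Interpolate linearly. Then $\dot G=G\dot\Sigma G$, and \eqref{rows} controls the rows, the columns and $\cK$. The variation of one field $\sfc_e$ gives
\[
\dot S=a_e(S-1)+(S-1)a_e^*+(S-1)b_e(S-1),
\]
with blocks $a_e,b_e=O(\alpha)$ at $e$. The resulting $\dot\cD$ annihilates constants. So it equals $-2\re\tr(\tilde f\dot S\tilde hS^*)$, which is $O(\alpha\sqrt{\sfe_e(f)\sfe_e(h)})$ by \eqref{ward}. Sum over $e$ using \eqref{local}, and integrate.

(ii) A vector in the kernel of $K+\Sigma_e$ vanishes on the other open edges. This kernel is therefore independent of the fields, and it is trivial. So $\sfc\mapsto\mathsf C$ is a holomorphic self-map of $\mathbb H^\cA$. By the Schwarz--Pick lemma \cite{Kob}, it does not increase the Kobayashi metric
\begin{equation}\label{kob}
\max_e\big\|(\im\sfc_e)^{-1/2}\,\dd\sfc_e\,(\im\sfc_e)^{-1/2}\big\|.
\end{equation}
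Hence each step of the iteration of this map moves the fields by $O(\delta)$. The derivative of the map is $\cK$ composed with bounded block diagonal operators. By (i), its $\ell^2$ norm is at most $1/2$ within distance $\kappa$ of the initial fields. After $\Lambda$ steps the increments are thus at most $\delta$ in $\ell^2$, and they keep decreasing geometrically.
\end{proof}

\subsection{Locality}

Call $Q$ \emph{nonresonant} if $\dist(E,\operatorname{spec}H_Q)\ge e^{-\Lambda/3}$, where $H_Q$ is the restriction of $H$. In any configuration,
\[
\|(H_Q-E-K)\psi\|^2\le CM\|B^*\psi\|^2\le CM\|\psi\|\|K\psi\|.
\]
So in a nonresonant cube all configurations satisfy
\begin{equation}\label{wegner}
\|G\|\le CMe^{2\Lambda/3}\le e^\Lambda.
\end{equation}
The resonant energies have measure at most $2|Q|e^{-\Lambda/3}$, where $|Q|$ is the number of sites. By Fubini's theorem,
\begin{equation}\label{fubini}
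\P(Q\text{ is resonant})\le e^{-\Lambda/10}\quad\text{for $E$ outside a set of measure }e^{-\Lambda/10}.
\end{equation}

We say that $K$ is \emph{$R$-damped} at $x$ if $|\psi(x)|\le\frac12\max_{B(x,2R)}|\psi|$ whenever $K\psi=0$ on $B(x,R)$. This depends only on the configuration near $x$.

\begin{lemma}\label{lem:loc}
Suppose that all resolvents concerned have norm at most $e^\Lambda$.
\begin{enumerate}
\item[(i)] If $K$ is $R$-damped on $B(x,\Lambda^2R)$, then $G_{xy}$ changes negligibly when the configuration or the domain is altered outside $B(x,2\Lambda^2R)$.
\item[(ii)] Let $R_1\ge C(n+1)\Lambda^2R$. If $K$ is $R$-damped on $B(x,R_1)$, except within distance $O(R)$ of $n$ points, then $G_{xy}$ and $G_{yx}$ are negligible for $|x-y|\ge R_1$.
\item[(iii)] If $G_{xy}$ is negligible for $|x-y|\ge R-1$, then $K$ is $R$-damped at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), iterate the damping inequality for the difference of the two columns. For (ii), choose a damped shell of thickness $\Lambda^2R$ around $x$, and let $\chi$ be the indicator of the ball bounded by its middle sphere. Then $G_{xy}=(G[K,\chi]G)_{xy}$, and the column $G\delta_y$ is negligible near that sphere. The entry $G_{yx}$ is treated in the same way. For (iii), write $\psi(x)=(G[K,\chi]\psi)(x)$ with $\chi=\mathbf 1_{B(x,R)}$.
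\end{proof}

The reference network is local as well. Call the open edges \emph{$R$-dense} in a region if each cube of side $R\ge D$ in it contains at least $M^2$ of them. On such a cube $\square$, the Poincar\'e--Sobolev inequality gives
\[
M\int_\square v^2\le CR^d\Big(M\int_{3\square}|\nabla v|^2+\lambda^2\sum_{x_e\in\square}|(Jv)_e|^2\Big).
\]
Test the equation of the potential against exponentially weighted multiples of $v$. This shows that, across a dense region, the energy of $v$ beyond distance $r$ from the support of $h$ decays at least like $e^{-cr/R^d}$. Suppose now that the edges are dense in $B(x_e,\Lambda^2R^d)$. Up to negligible errors, the row and column $e$ of $\cD^\sigma$ are then supported in that ball, depend only on it, and annihilate constants. We refer to these facts as \emph{screening}.

\section{Closing edges at random}\label{sec:round}

Suppose that the values $V_e$ on a set $\mathcal C\subset\cA$ are independent of the configuration. In a \emph{round}, each edge of $\mathcal C$ is closed at rate one during a unit of time, and then the fields are reset.

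\begin{lemma}\label{lem:round}
Consider a regular configuration with $\delta=0$ and $Y\le y^2$, where $y\prec\eps$ and $\beta\le\kappa y^2$. With overwhelming probability a round has the following effects.
\begin{enumerate}
\item[(i)] The remaining active blocks $G_{ab}$ and fields $\sfc_a$ move by $\prec y$.
\item[(ii)] Afterwards $Y\le(1+\kappa^{1/3})y^2$. If $\mathcal C=\cA$ and initially $\lambda^2\max\gamma_{ab}^4\le\kappa y^2$, then afterwards $Y\le y^2/2$.
\item[(iii)] The cost is $\prec\kappa^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Stop the process if $Y$ exceeds $2y^2$, if the sum of the increments of $\cK$ or of the forms $X$ exceeds $\kappa$ in norm, or if a block moves by more than twice the bound in (i). The estimates below show that this does not occur.

\emph{Entries.} The jump of $G_{ab}$ is $d_b=-G_{ae}tG_{eb}$. We have $\sum_e|d_b|^2\le Cy^2$, and the drift is $O(\delta)$ by \eqref{tq} and \eqref{rows}. By \eqref{freed} and Gronwall's inequality, the blocks move by $\prec y$ and $\delta\prec y$. Lemma \ref{lem:reset} gives (i). It also shows that the reset costs $\prec y$ and changes $Y^{1/4}$ by $\prec y$, which is harmless for (ii) and (iii).

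\emph{Fourth moments.} For scalar $v\ge0$, the sum $\sum_{a\ne b}v_a|S_{ab}|^2v_b$ is minus the off-diagonal part of $\cD(v,v)$. Compare it with \eqref{ref}, using $J^*AJ\ge0$. This gives
\begin{equation}\label{mix}
\lambda^4\sum_{a,b}v_a\gamma_{ab}^2v_b\prec\kappa\|v\|_2^2+\beta\|v\|_1^2.
\end{equation}
Fix $a$ and take $v=\gamma_{a\cdot}^2$. Then, for any values of the $V_e$,
\begin{equation}\label{Pi}
\sum_e\sum_b\lambda^2\big(\gamma_{ab}^2|d_b|^2+|d_b|^4\big)\prec\kappa y^2+\beta+y^4\prec\kappa y^2.
\end{equation}
The jump of $\|\gamma_{a\cdot}\|_4^4$ has three parts. The part of order at least two in $d$ is controlled by \eqref{Pi}. The linear part is $4\lambda^2\sum_b\gamma_{ab}^2\re\tr(G_{ab}^*d_b)$. By Cauchy--Schwarz and \eqref{Pi}, the sum over $e$ of its squares is $\prec\kappa y^4$. By \eqref{rows} with $p=4$, its drift is $O(y^{3/2}\delta)$. These two parts therefore contribute $\prec\kappa^{1/2}y^2$.

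The third part is the loss $-\lambda^2\gamma_{ae}^4\le0$. Under the additional hypotheses of (ii), its drift is $-\|\gamma_{a\cdot}\|_4^4$ and the sum of its squares is $\prec\kappa y^4$. The final value is then at most $(e^{-1}+o(1))y^2$. Columns are treated in the same way. This proves (ii).

\emph{The operator $\cK$.} The part of its jump that is quadratic in $t$ is $\cK_{\cdot e}T_e\cK_{e\cdot}$ without the diagonal blocks, where $T_eZ=\lambda^{-2}tZt$. It contributes $\prec\kappa^2$. One linear part sends $h$ to $(-G_{ae}tu_a)_a$, where $u_a=\lambda^2\sum_{b\ne a,e}G_{eb}h_bG_{ba}$. By \eqref{ward},
\[
\|u\|_2^2+\|u\|_\infty^2\le C\lambda^2\sum_b\gamma_{eb}^2|h_b|^2.
\]
Hence $\sum_e\sum_a|G_{ae}tu_a|^2\le Cy|h|^2$. The other linear part and the adjoints obey the same bound. Their drift is $O(\delta)$ by \eqref{rows}. So the linear parts contribute $\prec y^{1/2}$.

\emph{The form $\cD$.} Put $\mathsf a(h)=S_{e\circ}hS_{e\circ}^*$ and $\mathsf a'(f)=S_{\circ e}^*fS_{\circ e}$. By \eqref{close}, the new form minus the Schur complement of the old one is
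\[
X_e(f,h)=-2\re\tr\big(qS_{e\circ}hS_{\circ\circ}^*fS_{\circ e}\big)-\big\langle\mathsf a'(f),\,q\mathsf a(h)q^*-\cD_{ee}^{-1}\mathsf a(h)\big\rangle.
\]
As a form on all remaining open edges it annihilates constants. So we may replace $h$ by $\tilde h$, and $f$ by $\tilde f$ if we wish.

For the variance we replace only $h$. Let $u=S_{e\circ}\tilde hS_{\circ\circ}^*$, so that $|u|^2\le\sfe_e(h)$. Note that $|\mathsf a(\tilde h)|\le C\lambda\sfe_e(h)^{1/2}$. The block at $a$ of the functional $X_e(\cdot,h)$ is bounded by $C\lambda\gamma_{ae}(|u_a|+\lambda^2\gamma_{ae}\sfe_e(h)^{1/2})$. Thus \eqref{hardy} gives
\[
\|X_e(\cdot,h)\|_*^2\le C\sum_a\gamma_{ae}^2|u_a|^2+C(Y+\beta)\sfe_e(h).
\]
If the active edges are disjoint, \eqref{local} yields, for any values of the $V_e$,
\begin{equation}\label{var}
\sum_e\|X_e(\cdot,h)\|_*^2\le C\big(\max\gamma_{ab}^2+\beta\big)\en h^2.
\end{equation}
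If $a$ meets $e$, we use $|u_a|^2\le C\lambda^2\sfe_e(h)+C\lambda^4|h_a-h_e^0|^2$ instead. In this case $D=1$, each edge meets $O(\eps^2M)$ others, and $|(Jv)_a-(Jv)_e|^2\le C\int_{B(x_e,3)}|\nabla v|^2$. Splitting $h=(h-Jv)+Jv$ shows that these pairs contribute $O(\eps^2)\en h^2$. In both cases the left side of \eqref{var} is $\prec\eps^2\en h^2$. The same holds for the adjoints.

For the drift we replace both arguments. The first term of $\E X_e$ is $O(\delta\sqrt{\sfe_e(f)\sfe_e(h)})$. The second is $-\langle\mathsf a'(\tilde f),N_e\mathsf a(\tilde h)\rangle$, where $N_eZ=\E qZq^*-\cD_{ee}^{-1}Z$. By \eqref{optical} and \eqref{tq},
\[
\|N_e\|\le CM,\qquad|N_e\cD_{ee}1|+|N_e^*\cD_{ee}^*1|\le C\delta.
\]
Let $v$ be the potential of $h$, and $\cR=\cD-\cD^\sigma$. Then
\[
\mathsf a(\tilde h)=\cD_{ee}h_e^\perp-(\cD h)_e=A_e\big((Jv)_e-h_e^0\big)+(\cD_{ee}-A_e)h_e^\perp-(\cR h)_e.
\]
Since $\|\cD_{ee}-A_e\|\prec\kappa\lambda^2$, this equals $w_e\cD_{ee}1+r_e$ with scalars $w_e$, where $\lambda^2\sum w_e^2\le C\en h^2$ and $M\sum|r_e|^2\prec\kappa^2\en h^2$. There is an analogous formula for $\mathsf a'(\tilde f)$, with $\cD_{ee}^*1$. So the drift is $\prec\delta+\kappa^2$. Now \eqref{freed} and \eqref{add} prove (iii).
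\end{proof}

For disjoint active edges, \eqref{close} and \eqref{var} also give a deterministic bound. With $\bar\gamma=\max\gamma_{ab}$,
\begin{equation}\label{one}
\text{closing one active edge costs }C(\bar\gamma+\sqrt\beta)\text{ and moves the blocks by }C\bar\gamma^2,\text{ whatever its value.}
\end{equation}

\begin{corollary}\label{cor:any}
Consider a regular configuration and a fixed set $\cV\subset\cA$. With overwhelming probability, a reset and $\Lambda^3$ rounds close $\cA\setminus\cV$ at cost $\prec\kappa^2$, and move the blocks and fields by $\prec\eps$. Moreover, let $G^\cV$ be obtained by closing $\cA\setminus\cV$ and keeping the original fields. Then $|G^\cV_{ab}|\le C$ for all $a,b\in\cA$, with overwhelming probability.
\end{corollary}

\begin{proof}
The first claim follows by iterating Lemma \ref{lem:round}. For the second, apply the first to $\cV\cup\{a,b\}$, restore the fields by Lemma \ref{lem:reset}(i), and close $a,b$ by \eqref{close} if necessary.
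\end{proof}

\section{The first scale}

\subsection{States and good cells}

Give the edges independent labels $\zeta_e$, uniform on $[0,1]$. A \emph{scale} is a density $\rho=e^{-n}$ with $n\in\mathbb N$. It comes with the lengths
\[
D=\rho^{-1/(3d)},\qquad R=\rho^{-10d},\qquad L\asymp R^{2d},
\]
and with numbers $\sigma$ and $\eps=\kappa^{10}\ge\rho^{1/(10d)}$. At the first scale we take $D=1$ instead. We round $L$ so that $WL$ is an integer and each $L$ divides the next. For a \emph{cell} $i\in\Z^d$ let $Q_i(a)$ be the cube with centre $iL$ and side $2aL$.

A \emph{state} is a random configuration on the whole lattice, built from the $(V_e,\zeta_e)$ and from auxiliary independent variables, with the following properties.
\begin{itemize}
\item Its value at an edge is determined by the variables within distance $500L$. Its law is invariant under $L\Z^d$ and under the symmetries of the cube.
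\item Open edges have $\zeta_e\le\rho$. The state does not change if their values are altered, or if their labels are altered within $[0,\rho]$.
\item Except at the first scale, open edges are more than $2D$ apart.
\end{itemize}
By the second property, conditionally on the state, the values and labels of the open edges are independent. The values have their original law and the labels are uniform on $[0,\rho]$.

The cell $i$ is \emph{good} if the restriction of the state to $Q_i(20)$ satisfies (G1) and (G2).
\begin{itemize}
\item[(G1)] $\|G\|\le e^\Lambda$, $K$ is $R$-damped on $Q_i(15)$, and the open edges are $R$-dense. At the first scale, each site lies in at most $2\rho M$ open edges.
\item[(G2)] Let $\cA$ consist of the open edges in $Q_i(10)$. Then $\delta\le\eps$, $\gamma_{ab}\le\eps$ for disjoint $a,b$, $\|\cK\|\le\kappa$, and $\en{\cD-\cD^\sigma}\le\kappa$.
\end{itemize}
Let $p$ be the probability that a cell is bad, and put $\sigma_0=2(\im m)^2W^d/(d+2)$.

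\begin{proposition}\label{prop:msa}
For every small $c_1>0$ there is a constant $\mathfrak a$ such that, for $E$ outside a set of measure $o(1)$, there are states at scales $n_0=\lfloor c_1\log M\rfloor<n_1<\cdots$ with
\[
n_{k+1}\le n_k^{2\mathfrak a},\qquad\Lambda_k=n_k^{7\mathfrak a^2},\qquad p_k\le\exp(-n_k^{3\mathfrak a}).
\]
Uniformly in $k$ they satisfy \eqref{small}, $\sigma=(1+o(1))\sigma_0$, $\sfc_e=m+o(1)$ and $\P(e\text{ is open})\ge(1-M^{-2})\rho$.
\end{proposition}

\subsection{The initial estimate}

Here $\Lambda$ is a power of $\log M$. Let $\mathsf S_{xy}=\E|H_{xy}|^2$ and $H_s=\sum_{\zeta_e>s}V_e$. We write $Z^+=Z$ and $Z^-=Z^*$.

\begin{lemma}\label{lem:flow}
Let $c_0>0$ be small enough, and work on a torus of side at most $M^2$. Let $|\re z|\le2-\theta$, $0\le\im z\le1$, $M^{-1/10}\le s\le1$ and $\eta:=s+\im z\ge M^{-c_0}$. Put $m=m(z)$, $G=(H_s-z-sm)^{-1}$ and $T^\pm_{xy}=G_{xy}G^\pm_{yx}$. With overwhelming probability,
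\[
\max_{x,y}|G_{xy}-m\delta_{xy}|+\|T^\pm-\Theta^\pm\|\le M^{-1/4},\qquad\Theta^\pm=\frac{mm^\pm}{1-(1-s)mm^\pm\mathsf S}.
\]
\end{lemma}

\begin{proof}
Decrease $s$ from $1$, where $G=m$. Each missing edge is added at rate $1/s$. Put $\mathsf S^s_{xy}=s^{-1}\mathsf S_{xy}\mathbf 1(\zeta_{xy}\le s)$. By \eqref{freed} we may assume throughout that $\|\mathsf S^s-\mathsf S\|\le M^{-1/3}$, and that the row sums of $\mathsf S^s$ are $1+O(M^{-1/3})$.

Let $\omega=\max|G_{xy}-m\delta_{xy}|$, and stop if $\omega>1$. The Ward identity bounds the squared norms of the rows and columns of $G$ by $C/\eta$. Hence $\|T^\pm\|\le C/\eta$, and the same holds for $\Theta^\pm$. The jump of $G$ is $-GtG$, with $t=V_e-V_eG_{ee}V_e+O(\lambda^3)$. Including the motion of $sm$, the drift is $GZG$ with $\|Z\|\le C(\omega+M^{-1/3})$. The variance rate of an entry is $O((sM)^{-1}\eta^{-4})$. Gronwall's inequality gives $\omega\prec M^{-1/3}\eta^{-C}$.

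For diagonal $f,h$ put $F=G^\pm fG$ and $F'=GhG^\pm$. The drift of $\tr(fGhG^\pm)$ is
\[
\sum_{x,y}\mathsf S^s_{xy}\big(F_{xx}F'_{yy}+\E\xi^2\,F_{xy}F'_{xy}\big)+O\big((\|Z\|+\lambda)\eta^{-4}|f||h|\big).
\]
The second sum is at most $(sM)^{-1}|F||F'|$. So the drift of $T^\pm$ is $T^\pm\mathsf ST^\pm$, up to an error $\prec M^{-1/3}\eta^{-C}$ in norm. The jumps of $T^\pm$ are $O(\lambda\eta^{-4})$. Since
\[
\sum_{x,y,u}\mathsf S^s_{xy}|G_{ux}|^2|F'_{yu}|^2\le(sM)^{-1}\eta^{-2}|F'|^2,
\]
and the remaining terms carry a further factor $\lambda^2$, the variance rates in \eqref{freed} are $O((sM)^{-1}\eta^{-C})$. As $-\partial_s\Theta^\pm=\Theta^\pm\mathsf S\Theta^\pm$, Gronwall's inequality gives $\|T^\pm-\Theta^\pm\|\prec M^{-1/3}\eta^{-C}$.
\end{proof}

The first state has $\cU=\{\zeta_e\le\rho\}$, $\sfc_e=m$, $\sigma=\sigma_0$ and $\eps=\rho^{1/(10d)}$.

\begin{lemma}\label{lem:first}
If $c_1/c_0$ is small enough, a cell of the first state is good with overwhelming probability. This remains true if $K$ is perturbed by a Hermitian matrix of range one and norm at most $M^{-c_0/3}$.
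\end{lemma}

\begin{proof}
By \eqref{freed}, the numbers of open edges are as required, $\|K\|\prec1$, and $-\im K\ge c\rho$. Since $K$ has range one, Bernstein's inequality gives $\|e^{a\cdot x}Ke^{-a\cdot x}-K\|\le C|a|\|K\|$ for $|a|\le1$. Hence $|G_{xy}|\le C\rho^{-1}e^{-\rho^2|x-y|}$, and (G1) follows.

By Lemma \ref{lem:loc}(i) we may compute $G$ on a torus containing the cube. There $\sum\Sigma_e=\rho m+O(M^{-1/3})$. So Lemma \ref{lem:flow} applies with $z=E$ and $s=\rho$, with error $M^{-c_0/4}$. This bounds $\delta$ and $\gamma_{ab}$.

Let $(J_0v)_e$ be the diagonal matrix of the two values of $v$ on $e$. The matrix $\sum_eh_e$ has diagonal $J_0^*h$, of norm at most $(2\rho M)^{1/2}|h|$. Its off-diagonal part has norm at most $|h|$. Also $\|\Theta^+\|\le C$, because $E$ is in the bulk and $\mathsf S\ge-1+c$. Hence $\|\cK\|\le C\rho$, and \eqref{form} gives
\[
\cD=\mu\big(1-\lambda^2J_0\Theta^-J_0^*+O(M^{-c_0/5})\big)=\mu\Big(\Big(1+\frac{\lambda^2}{1-\rho}J_0(1-\mathsf S)^{-1}J_0^*\Big)^{-1}+O(M^{-c_0/5})\Big)
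\]
in operator norm on $\cA$. The second equality uses the Woodbury formula, the exponential decay of $\Theta^-$, and $\lambda^2J_0^*J_0=\rho+O(M^{-1/3})$ inside the cube. Since $\lambda^2|h|^2\le CL^2\en h^2$ on $\cA$, the error is at most $\rho$ in the energy norm.

It remains to compare $\mu^{-1}\lambda^2(1-\rho)^{-1}J_0(1-\mathsf S)^{-1}J_0^*$ with $J(-\sigma_0\Delta)^{-1}J^*$. In both, frequencies $|k|\ge\rho^{1/4}$ contribute $O(\rho^{1/2}M)$ in operator norm. At lower frequencies $1-\hat{\mathsf S}(k)=(1+O(\rho^{1/2}))|k|^2/(2d+4)$. Moreover $\lambda^2|J_0v-Jv|^2\le C\rho M\int|\nabla v|^2$ if $v$ contains only such frequencies. Altogether $\en{\cD-\cD^{\sigma_0}}\le C\rho^{1/2}\le\kappa$.
\end{proof}

\section{From one scale to the next}\label{sec:step}

Consider a state at scale $\rho=e^{-n}$. Put $s_j=\rho^{\mathfrak b^j}$ and $D_j=s_j^{-1/(3d)}$. Here $\mathfrak b$ is an integer constant so large that $D_1\ge(ML)^{100d}$ at all scales. A \emph{short step} has $j_*=40$. A \emph{long step} has $j_*=j_0+40$ with $j_0=\lceil10\log n\rceil$. The new scale is $\rho'=s_{j_*}$, and its parameters carry primes. Throughout, $\Lambda$ is at most a fixed power of $n$.

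\begin{proposition}\label{prop:step}
Suppose that $p\le L'^{-10d}$, and that the bound in \eqref{fubini} holds for $Q'_0(20)$ and $Q'_0(200)$. Then there is a state at scale $\rho'$ with $\kappa'=\kappa^{5/4}$, $|\sigma'/\sigma-1|\le C\kappa$ and $|\sfc'_e-\sfc_e|\le\kappa$. It has $p'\le Ce^{-\Lambda/10}$ after a long step, and $p'\le Ce^{-\Lambda/10}+CL'^dp$ after a short step.
\end{proposition}

We first work near one new cell, in the cube $Q=Q'(200)$. We assume that its resolvent has norm at most $e^\Lambda$. We also assume that $Q$ meets at most $\Lambda^2$ bad cells in a long step, and none in a short step. Let $\cB$ be the set of open edges in $Q'(100)$ within distance $30L$ of the cube $Q_i(1)$ of a bad cell $i$. The other open edges in $Q'(100)$ are active.

\subsection{Homogenization}

\begin{lemma}\label{lem:hom}
There is a deterministic $\sigma'=\sigma+O(\kappa M)$ such that, outside an event of negligible probability, these assumptions imply the following.
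\begin{enumerate}
\item[(i)] The configuration in $Q$ is regular.
\item[(ii)] Let $\cV\subset\cA$ be any $2D'$-separated set that is $R'$-dense in $Q'(100)$. Let $\cD^{\sigma'}_\cV$ be its reference form with radius $D'$. On functions supported in $Q'(10)$ we have $\en{\Sch_\cV\cD-\cD_\cV^{\sigma'}}\prec\kappa^2$, in the energy norm of $\cV$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\cR=\cD-\cD^\sigma$. We use Lemma \ref{lem:loc} and screening, and omit negligible errors. Near a good cell $i$, the objects $G$, $\cK$ and $\cR$ have range at most $L/10$ and agree with those computed in $Q_i(20)$. There $\cR$ annihilates constants. This gives all of (i) except the bound on $\cR$.

\emph{Reduction to a coarse matrix.} Let $\chi_i$ be the partition of unity by products of tent functions, supported in $Q_i(1)$. Given $h$, take a near minimizer $v$ for $\en h$ supported within distance $L$ of $\cA$; screening allows this. Let $v_i$ be the mean of $v$ over $Q_i(1)$, and $\bar v=\sum v_i\chi_i$. Then $h=J\bar v+\sum_ih^i$, where $h^i=\chi_i(h-Jv)+J(\chi_i(v-\bar v))$, and
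\begin{equation}\label{pieces}
\sum_i\en{h^i}^2\le C\lambda^2|h-Jv|^2+CM\int\big(|\nabla(v-\bar v)|^2+L^{-2}|v-\bar v|^2\big).
\end{equation}
By Poincar\'e's inequality, both \eqref{pieces} and $ML^{d-2}\sum_{i\sim j}|v_i-v_j|^2$ are $O(\en h^2)$. Decompose $f$ in the same way, with $u$ in place of $v$. In a term of $\cR(f,h)$ containing some $f^i$ or $h^i$, subtract a local constant from the other argument and apply (G2). These terms add up to $O(\kappa)\en f\en h$.

What remains is $ML^{d-2}\sum r_{ij}u_iv_j$. Here $r_{ij}=\cR(J\chi_i,J\chi_j)/(ML^{d-2})$, computed in $Q_i(20)$, if $i$ is good and $|i-j|_\infty\le3$. Otherwise $r_{ij}=0$. The array $r$ is stationary, has a bounded range of dependence, and is $O(\kappa)$. In $Q$ its row and column sums vanish, except at $O(\Lambda^2)$ indices. The matrix $\E r$ has cubic symmetry and row sums $O(p)$. So it is a multiple of the lattice Laplacian to leading order, and it contributes $O(\kappa)\en f\en h$.

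\emph{Fluctuations.} Let $\mathring r=r-\E r$, and let $\phi_k$ be the uniform law on $\{0,\dots,2^k-1\}^d$. We claim that for sequences $u,v$ supported in $Q'(101)$ and for $2^k\le L'/L$,
\begin{equation}\label{fluct}
|\mathring r(\phi_k*u,\phi_k*v)|\prec\kappa2^{-k/2}\|\nabla u\|\|\nabla v\|,
\end{equation}
with norms in $\ell^2(\Z^d)$. First, for any sequence $w$ supported in $Q'(150)$,
\begin{equation}\label{dyadic}
|\mathring r(\phi_k*w,\phi_k*v)|\prec\kappa2^{-kd/2}\|w\|\|\nabla v\|.
\end{equation}
To see this, put $\tilde v=\phi_k*v$ and write $\tilde v_j=(\tilde v_j-\tilde v_i)+\tilde v_i$. The differences lead to the kernels $\sum_i\phi_k(i-x)\mathring r_{i,i+z}\phi_k(i-y)$. By Hoeffding's inequality their entries are $\prec\kappa2^{-3kd/2}$, so their norms are $\prec\kappa2^{-kd/2}$. The term $\tilde v_i$ multiplies a row sum. At the exceptional indices we use $\|\phi_k*w\|_\infty\le2^{-kd/2}\|w\|$ and the Sobolev bound $\|v\|_\infty\le C\|\nabla v\|$. The row sums $O(p)$ are harmless because $\|v\|\le CL'\|\nabla v\|$. This proves \eqref{dyadic}, and the transposed bound holds as well.

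Now $\phi_k*u-\phi_{k+1}*u=\phi_k*w$ with $\|w\|\le C2^k\|\nabla u\|$. At the largest $k$, Poincar\'e's inequality gives $\|u\|\le C2^k\|\nabla u\|$. Telescoping proves \eqref{fluct}, because $1-d/2\le-1/2$. The case $k=0$ completes the proof of (i).

\emph{Proof of (ii).} Let $\en f=\en h=1$. Let $v$ be the potential of $h$ for the network $\cV$ with radius $D$, and let $\psi=h-Jv$ on $\cV$, extended by zero. Then $Jv+\psi$ is the $\cD^\sigma$-harmonic extension of $h$ to all open edges.

Let $v'$ be the convolution of $v$ with a smooth radial bump of radius $D'/2$. By Newton's theorem, $v-v'$ is supported in the disjoint balls $B(x_e,D')$, $e\in\cV$, and has energy $O(1/(MD))=O(\eps^3)$. Moreover,
\[
D'^{d-2}\|v'\|_\infty^2+D'^2\int|\nabla^2v'|^2+D'^d\Big(\|\nabla v'\|_\infty^2+\sum_{e\in\cV}\sup_{B(x_e,D')}|\nabla v'|^2\Big)\le C/M.
\]
So $v'$ can be cut off near the bad cells at an energy cost $O(\eps^2)$. By screening it can also be cut off outside $Q'(50)$. Call the result $v''$. Then $h''=Jv''+\psi$ is supported on $\cA$ and is within $O(\eps)$ of the harmonic extension. Define $u$, $u''$ and $f''=Ju''+\psi'$ from $f$ in the same way, using the transposed form. By (i) and \eqref{schur},
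\[
(\Sch_\cV\cD)(f,h)=\cD_\cV^\sigma(f,h)+\cR(f'',h'')+O(\Lambda^C\kappa^2).
\]

By separation, $\cR(\psi',\psi)$ involves only the diagonal blocks of $\cR$, so it is $O(\eps)$. In the mixed terms we subtract a constant near each $e\in\cV$, and they are $O(\eps)$ by the last bound on $v'$. For $Ju''$ and $Jv''$ the quantity \eqref{pieces} is $O(\eps^2)$. Their coarse sequences are within $O(\eps)$, in energy norm, of their convolutions with $\phi_k$, where $2^k\asymp(D'/L)^{1/2}$. So \eqref{fluct} lets us replace $r$ by $\E r$. Taylor expansion and cubic symmetry give
\[
\cR(f'',h'')=aM\int\nabla u\cdot\nabla v+O(\Lambda^C\eps),\qquad a=-\frac1{2d}\sum_z|z|^2\,\E r_{0z}.
\]
This is the first-order change of $\cD^\sigma_\cV(f,h)$ under $\sigma\mapsto\sigma':=\sigma+aM$. Finally, by Newton's theorem, replacing $D$ by $D'$ changes $(\cD_\cV^{\sigma'})^{-1}$ only on the diagonal, by $O(\eps^3)$.
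\end{proof}

\subsection{Spatial decay}

Let $\cP_0$ be the set of open edges of the state. Let $\cP_j$ consist of those $e\in\cP_{j-1}$ with $\zeta_e\le s_j$ such that no other edge of $\cP_0$ within distance $2D_j$ has label at most $s_j$. Conditionally on the state,
\begin{equation}\label{thin}
\P(e\in\cP_j\mid\zeta_e\le s_j)\ge1-\sum_{i\ge1}s_i^{1/2}.
\end{equation}

\begin{lemma}\label{lem:decay}
Assume that the configuration in $Q$ is regular, and let $1\le j\le j_*$ and $s=s_j$. Outside an event of negligible probability, the following holds if $Q$ is nonresonant. Close $\cA\setminus\cP_j$, change the fields by at most $\kappa$, and close any $1/s$ further edges. Then $G_{xy}$ and $G_{yx}$ are negligible for $x\in Q'(150)$ and $|x-y|\ge s^{-9d}$.
\end{lemma}

\begin{proof}
Let $G,S,B$ refer to the initial configuration. Let $\cP$ be the set of edges that remain open when $\cA\setminus\cP_j$ is closed, and let $G^\cP$ be the resolvent with unchanged fields. Fix $x$ at distance at least $s^{-6d-8}$ from the bad cells and from $\partial Q$. Put $\psi=G^\cP\delta_x$ and $u=B^*\psi$.

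Then $K\psi=\delta_x+Ba$, where $a_e=0$ on $\cP$, and $a_e=-\Gamma_e^{-1/2}(V_e+\Sigma_e)\Gamma_e^{-1/2}u_e$ otherwise. Therefore
\[
b:=a+2\ii u=Sa+2\ii B^*G\delta_x.
\]
Here $|b_e|=2|u_e|$ on $\cP$, and $|b_e|=|a_e|\le C|u_e|/\lambda$ off $\cP$. Let $w=\exp(c\Lambda^2\min(s^6|\cdot-x|,1))$, with $c$ small. Where $w$ varies, $S$ has range $L$ up to negligible errors. Hence $\|wSw^{-1}\|\le1+s^5/M$. Comparing $|wb|^2$ with $|wa|^2$, we get
\begin{equation}\label{flux}
|wu\mathbf 1_\cP|^2\le Cs^5|wu|^2+e^{4\Lambda}.
\end{equation}

Next we show that $\cP$ samples $u$ fairly. For active $e$, resample the labels within distance $2D_j$ of $e$, conditionally on $e\in\cP$. Call the results $\cP^e$ and $u^e$. By \eqref{thin}, the law of $\cP^e$ is at most $2/s$ times that of $\cP$. The two sets differ only within distance $4D_j$ of $e$, where there are at most $1/s$ edges. By Corollary \ref{cor:any}, the active blocks of $G^{\cP\cap\cP^e}$ are bounded with overwhelming probability. Two resolvent identities then give
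\[
|u_e|\le C\sum_{|x_f-x_e|\le4D_j}\big(|u_f|\mathbf 1_\cP(f)+|u^e_f|\mathbf 1_{\cP^e}(f)\big).
\]
Take expectations on the event of nonresonance, which does not depend on the labels. By \eqref{wegner}, the exceptional event contributes at most $1$. We obtain $\E|wu|^2\le s^{-4}\E|wu\mathbf 1_\cP|^2+1$. Together with \eqref{flux} this gives $\E|wu|^2\le e^{5\Lambda}$.

By Markov's inequality, $u$ is negligible beyond distance $s^{-6}$ from $x$. So $\psi=G\delta_x+GBa$ is negligible beyond distance $2s^{-6}$. The adjoint is treated in the same way, and we take a union bound over $x$.

A change of the fields adds $G^\cP BZ(1-B^*G^\cP BZ)^{-1}B^*G^\cP$ to the resolvent. Here $B$ is restricted to $\cP$, and $Z=O(\kappa)$ is block diagonal. Replace $s^6$ by $s^{6d+7}$ in $w$. Then $\|wB^*G^\cP Bw^{-1}\|\le2$, so the new resolvent is negligible beyond distance $2s^{-6d-7}$. By Lemma \ref{lem:loc}(iii), the new operator is $s^{-6d-8}$-damped away from the bad cells and from $\partial Q$. Further closings affect the damping only near the edges closed. Now apply Lemma \ref{lem:loc}(ii), with exceptional radius $O(s^{-6d-7})$ around these edges: in a shell free of bad cells it gives the range $C\Lambda^2s^{-6d-8}$, and crossing the bad cells multiplies this by at most $\Lambda^C$.
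\end{proof}

\subsection{Dilution}

We now run the following procedure in $Q$. It is stopped as soon as one of the stated bounds fails. Put $y_j=\eps^{(5/4)^j}$, and begin with a reset.

\emph{Epoch} $j\ge1$ has two parts. In the first, the active edges with labels in $(s_j,s_{j-1}]$ are closed in decreasing order of their labels. In the time $-\log\zeta$ these are rounds with $\mathcal C=\cA$. In the second, the remaining active edges outside $\cP_j$ are closed by $\Lambda^3$ rounds with auxiliary clocks. We claim that after epoch $j$,
\begin{equation}\label{epoch}
Y\le y_j^2,\qquad\max\gamma_{ab}\prec y_{j-1},\qquad\beta\le y_j^3.
\end{equation}

The last bound follows from $y_j\ge s_j^{1/(10d)}$. Put $y_{-1}=\eps$. By induction and Lemma \ref{lem:round}(i), disjoint edges have $\gamma_{ab}\prec y_{j-2}$ during epoch $j$. Hence both $\beta$ and $\lambda^2\max\gamma_{ab}^4$ are $o(\kappa y_j^2)$. Overlapping edges occur only in the first epoch of the first scale, where $\lambda^2=o(\kappa y_1^2)$. By Lemma \ref{lem:round}(ii), the first part has enough rounds to bring $Y$ below $y_j^2/2$, and the second keeps it below $y_j^2$.

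At the start of epoch $j$, the blocks between distinct edges of $\cP_j$ are negligible. This follows from Lemma \ref{lem:decay}, or from (G1) if $j=1$. During the epoch they move by $\prec y_{j-1}$. This proves \eqref{epoch}. The total cost is $\prec\kappa^2$, and the fields move by $\prec\eps$.

\subsection{Closing the bad regions}\label{sec:defects}

In a long step with $\cB\ne\emptyset$, we interrupt the procedure after epoch $j_0$. Put $y=y_{j_0}\le e^{-n^2}$ and $r=|\cB|$. Then $r$, $M$ and $\Lambda$ are at most $y^{-o(1)}$.

\begin{lemma}\label{lem:defect}
Outside an event of negligible probability, if $Q$ is nonresonant, one can close at most $y^{-1/10}$ adaptively chosen active edges and then all of $\cB$, so that the cost, the mismatch and $\max\gamma_{ab}$ are at most $y^{1/300}$.
\end{lemma}

\begin{proof}
By \eqref{one}, any $y^{-1/10}$ closings keep $\delta+\max\gamma_{ab}\le y^{1/2}$ and cost at most $y^{1/3}$. Let $\mathcal O$ be the set of open edges outside $\cB$. Put
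\[
X=S_{\mathcal O\cB},\qquad Z=X^*X+e^{-2\Lambda}=1+e^{-2\Lambda}-S_{\cB\cB}^*S_{\cB\cB},\qquad\hat X=XZ^{-1/2},\qquad\ell_a=|\hat X_a|^2.
\]
Define $Z'$, $\hat X'$ and $\ell'_a$ in the same way from $S^*$. Note that $\sum\ell_a\le2r$. Let $\tau=y^{1/100}$. As long as some active $e$ has $\max(\ell_e,\ell'_e)>\tau$, choose one such edge at random and close it.

Consider one closing, and let $N=Z^{-1/2}Z_{\rm new}Z^{-1/2}$ and $\omega=\min(1,\|N-1\|)$. By \eqref{close} and unitarity,
\[
N-1\le2\re(\hat X^*S_{\mathcal Oe}q\hat X_e).
\]
Since $\log x\le x-1-c\min(1,(x-1)^2)$, \eqref{tq} gives $\E\log\det N\le Cy^{1/2}-c\,\E\omega^2$. The new row $a$ of $X$, times $Z^{-1/2}$, is $\hat X_a+S_{ae}q\hat X_e$. Here $|S_{ae}q|\le Cy^{1/2}$ and $\sum_a|S_{ae}q|^2\le C$. So $\sum_{a\in\cA}\ell_a^2$ increases by at most $-\ell_e^2+Cr(\omega+y^{1/2})$. For a large constant $C_0$, the quantity
\[
\sum_{a\in\cA}(\ell_a^2+\ell_a'^2)+C_0r^2\tau^{-2}\log\det(ZZ')
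\]
therefore decreases in conditional mean by at least $\tau^2/2$ per step. It takes values in an interval of length $Cr^3\Lambda\tau^{-2}$. So, from any time on, the procedure ends within $y^{-1/20}$ steps with probability at least $1/2$. It thus ends within $y^{-1/10}$ steps with overwhelming probability.

Now close $\cB$. This adds $S_{\mathcal O\cB}qS_{\cB\mathcal O}$ to $S_{\mathcal{OO}}$. That matrix has norm at most $2$ by unitarity, and $\|q\|\le e^\Lambda$ by \eqref{wegner}. Hence it equals $\hat XU\hat X'^*$ with $\|U\|\le5$. Its active blocks are $O(\tau)$, and its active rows and columns are $O(\sqrt\tau)$. This bounds the change of $G_{ab}$ and of $\cK$ by $M^C\sqrt\tau$. The form $\cD(f,h)$ changes by at most $C|f\hat X||h\hat X'|$. By \eqref{hardy}, this is $O(M\tau+\beta r)\en f\en h$.
\end{proof}

We then reset and run the last $40$ epochs, restarting the sequence $y_j$ from $y^{1/300}$. Lemma \ref{lem:decay} allows for the additional closings. At the end $\max\gamma_{ab}+\sqrt\beta\le y^2$.

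\subsection{Conclusion of the induction}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Run the procedure separately around every new cell. A run does nothing if its initial assumptions or regularity fail. The new open edges are those of $\cP_{j_*}$ whose value no run has used. Each takes its field from the run of the nearest cell, with ties broken at random. It keeps its old field if that run failed. All rules are local and symmetric, so this defines a state.

Consider the cell $0$. Suppose that the runs with $|i|_\infty\le40$ succeed, that the conclusions of Lemmas \ref{lem:hom} and \ref{lem:decay} hold for them, and that their cubes and $Q'_0(20)$ are nonresonant. Suppose also that the new open edges are $R'$-dense in the cubes $Q'_i(100)$. By \eqref{thin}, density fails with negligible probability. Since goodness has a bounded range of dependence, the probability of more than $\Lambda^2$ bad cells is at most $(CL'^dp)^{c\Lambda^2}$, which is negligible. So these suppositions fail with at most the stated probability. We show that they make the cell $0$ good.

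In each of these runs, close the edges of $\cP_{j_*}$ used by the other runs. There are none in a short step. In a long step there are at most $y_{j_0}^{-1/5}$, and by \eqref{one} their effect is at most $\eps^2$. Each run now has
\[
\delta+\max\gamma_{ab}\prec\eps^2,\qquad\|\cK\|\prec\kappa^2.
\]
For the last bound, note that the initial $\cK$ is negligible on $\cP_{j_*}$. By \eqref{add} and Lemma \ref{lem:hom}(ii), run $0$ also has $\en{\cD-\cD^{\sigma'}}\prec\kappa^2$ on $Q'_0(10)$. Updating $A$ to the new fields changes this by $\prec\eps$.

On $Q'_0(40)$, the runs $0$ and $i$ differ only in their fields, by some $\mathsf d\prec\eps$. Change the fields of run $0$ by $\mathsf d$ there. By Lemmas \ref{lem:decay} and \ref{lem:loc}, its cavity fields on $Q'_0(38)$ become those of run $i$, up to negligible errors. Hence on that cube
\[
\mathsf d=\mathsf C'\mathsf d+O(\Lambda^C\eps^2).
\]
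The derivative $\mathsf C'$ has range $R'$ and $\ell^2$ norm at most $1/2$. Its norm for \eqref{kob} is at most $1+\Lambda^C\eps^2$. Iterating $\Lambda$ times gives $\mathsf d\prec\eps^2$ on $Q'_0(30)$.

So on $Q'_0(30)$ the fields of the new state are within $\prec\eps^2$ of those of run $0$. Lemmas \ref{lem:reset}(i), \ref{lem:decay} and \ref{lem:loc} now give (G1) and (G2) with $\kappa'=\kappa^{5/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:msa}]
Start from Lemma \ref{lem:first}. Choose $\mathfrak a$ so that a long step sends $n$ to at most $n^{\mathfrak a}$. Pass from $n_k$ to $n_{k+1}$ by one long step and $l$ short steps, where $l$ is a constant with $(5/4)^l\ge2\mathfrak a$. Use $\Lambda=\Lambda_k$ in all these steps.

Then $n_{k+1}\le n_k^{2\mathfrak a}$. The ratio $\log\kappa^{-1}/\log n$ does not decrease from $n_k$ to $n_{k+1}$, which gives \eqref{small}. After each of these steps $p\le e^{-\Lambda_k/20}\le\exp(-n_{k+1}^{3\mathfrak a})$. The energies excluded by \eqref{fubini} have total measure $O(\sum_ke^{-\Lambda_k/10})=o(1)$. The changes of $\sigma/\sigma_0$ and of the fields sum to $o(1)$.

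Finally, an open edge with label at most $\rho'$ is lost only through \eqref{thin}, or if there is a bad cell within distance $CL'$. The latter has conditional probability at most $CL'^dp/\rho$. These losses sum to less than $M^{-2}$.
\end{proof}

\section{Proof of the main results}\label{sec:end}

We first prove Proposition \ref{prop:res} along a sequence $(W,\rho_*)$. Passing to a subsequence, either $\rho_*=M^{-o(1)}$, or $\rho_*\le M^{-c_0}$ for all small $c_0$.

In the first case, apply Lemma \ref{lem:flow} with $z=E+\rho_*m(E)$ and $s=M^{-1/10}$, on a torus of side $M^2$. We have $\|H-H_s\|\prec M^{-1/20}$ and $1-|m(z)|^2=(1+o(1))\rho_*$. Test $\Theta^-$ on a plane wave. The Combes--Thomas estimate transfers the result to $\Z^d$, because $\|H\|\le C\sqrt M$. From now on we assume the second case.

\subsection{Sparse absorption}

Let $Q$ be the cube of side $2L_*$ around the origin, where $L_*=M\rho_*^{-2}$. Let $\cM$ be the set of its edges with $\zeta_e\le\rho_*$, and define
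\[
\sfn=\lambda^2\sum_{e\in\cM}P_e^*P_e,\qquad\hat G(z)=(H_Q-z-m(z)\sfn)^{-1},\qquad\hat X(z)=(\lambda^2\hat G_{ab}(z))_{a,b\in\cM}.
\]
The diagonal matrix $\sfn$ is independent of $H$. Fix a nonzero real $\chi\in C_c^\infty((-1,1)^d)$, and put $f(x)=\chi(x/L_*)\cos(\sqrt{\rho_*}\,\vartheta\cdot x)$.

\begin{lemma}\label{lem:sparse}
In measure on $(-2,2)$ times the probability space,
\[
\frac1{|\cM|}\sum_{e\in\cM}|\hat G_{ee}(E)-m|\to0,\qquad\frac{\tr(f\hat X(E)f\hat X(E)^*)}{\rho_*\sum_xf(x)^2}\to\mathfrak d.
\]
\end{lemma}

\begin{proof}
Fix $\theta$. Take the last state of Proposition \ref{prop:msa} whose density satisfies $\rho_*\le\rho^{\mathfrak b}$, or the first state if there is none. Call an open edge \emph{marked} if $\zeta_e\le\rho_*$. We add $V_e$ to $K$ for every marked edge, but keep that edge open. The bound \eqref{wegner} is unaffected.

We claim that cells remain good, with $R,\kappa,\eps$ multiplied by $\Lambda^C$, outside an event of probability at most $L_*^{-10d}$. For the first state this follows from Lemma \ref{lem:first}, since the added matrix has norm $\prec\sqrt{\rho_*}+\lambda$.

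For later states we also replace $\sfc_e$ by $(\sfc_e^{-1}+V_e)^{-1}$. With overwhelming probability $Q_i(20)$ contains $\prec1$ marked edges, so it suffices to consider one. It multiplies the row and column $e$ of $(G_{ab})$ by $1+O(\lambda)$. It changes the other rows and columns by $O(\eps)$ in $\|\cdot\|_2$ and $\|\cdot\|_\infty$. The cavity field at $e$ transforms like $\sfc_e$. By \eqref{hardy}, $|S_{e\circ}h|+|hS_{\circ e}|\le C\lambda\eps\en h$ before and after. Hence $\cD$ changes by $O(\eps)$ apart from its diagonal block at $e$. The same is true of $\cD^\sigma$, and the new diagonal blocks agree up to $O(\lambda^2\eps)$. Damping follows from \eqref{fubini} and Lemma \ref{lem:loc}. This proves the claim.

Exclude a further set of energies of measure $o(1)$ by \eqref{fubini}. With probability $1-o(1)$, the cube $2Q$ is nonresonant and meets no bad cell. The proof of Lemma \ref{lem:hom}(i) shows that its configuration is regular, with the open edges of $Q$ active. Let $\cV$ be the marked ones, and close the others by Corollary \ref{cor:any}. Now every entry of $H_Q$ is in place. On $\cV$ we have $G_{ee}=m+o(1)$, $\Sigma_e=\lambda^2(m+o(1))$ and
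\[
\cD(f,f)=(1+o(1))\min_v\Big(\mu|f-Jv|^2+\sigma_0\int|\nabla v|^2\Big).
\]

Let $\nu=4(\im m)^2\rho_*W^d$. We show that this minimum is $(1-\mathfrak d+o(1))\nu\int f^2$ in probability. Note that $\E|\cM\setminus\cV|=o(\rho_*|Q|)$, so $\mu|f|^2=(1+o(1))\nu\int f^2$. The choice $v=\mathfrak df$ gives the upper bound. By duality, the minimum is at least
\[
2\langle j,f\rangle-\mu^{-1}|j|^2-\sigma_0^{-1}\|J^*j\|_{\dot H^{-1}}^2,\qquad j=\mu(1-\mathfrak d)f.
\]
This gives the lower bound, provided that $J^*j$ may be replaced by $(1-\mathfrak d)\nu f$. The indicators of $\cV$ are independent for the first state. Otherwise they have range of dependence $CL$, and $\rho_*M^2L^d\le1$. So the fluctuation of $J^*j$ contributes $O(|j|^2/M)=o(\nu\int f^2)$ in mean. The mean of $J^*j$ is $f$ times an $L$-periodic measure of density $(1-\mathfrak d+o(1))\nu$, averaged over balls of radius $D$. The nonconstant Fourier modes of that measure have frequencies at least $1/L\gg\sqrt{\rho_*}$, so they also contribute $o(\nu\int f^2)$.

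By \eqref{form}, both assertions therefore hold for $X=(\lambda^2G_{ab})_{a,b\in\cV}$. Replacing $\Sigma_e$ by $\lambda^2m$ on $\cV$ changes $X$ by $o(1)|X|^2=o(\rho_*|Q|)$ in trace norm. Adding $\cM\setminus\cV$ and cutting along $\partial Q$ is a change of rank $o(\rho_*|Q|)$. Since $\|X\|+\|\hat X\|\le C$, the assertions pass to $\hat X$. Finally, $\theta$ was arbitrary.
\end{proof}

\subsection{Uniform absorption}

\begin{proof}[Proof of Proposition \ref{prop:res}]
Let $G^{+}$ and $G^{-}$ now denote $\hat G$ with a given edge $e$ added to $\cM$ and removed from it. We have
\begin{equation}\label{palm}
P_eG^+=(1-\lambda^2mG_{ee}^-)^{-1}P_eG^-=(1+O(\omega))P_eG^-,\qquad\omega=\min(1,\lambda^2|G^-_{ee}|),
\end{equation}
and similarly for columns. Choose $e$ uniformly in $Q$. By Lemma \ref{lem:sparse}, $G^+_{ee}(E)\to m$ in measure, and hence also $G^-_{ee}(E)\to m$.

The diagonal entries of $G^\pm(z)$ are Stieltjes transforms of probability measures. By Scheff\'e's lemma, these measures tend to the semicircle law in total variation, in mean. Fix a small $\alpha>0$ and put $z=E+\ii\alpha\rho_*$. It follows that $\tr\im G^\pm_{ee}$ is uniformly integrable in $E$, $e$ and the randomness, both at $E$ and at $z$. By the weak $L^1$ bound for Stieltjes transforms, $|G^\pm_{ee}(z)|$ is bounded in measure. Therefore
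\[
\Xi(E):=\E\Big[\min\big(1,\lambda|G^+_{ee}(z)|+\lambda|G^-_{ee}(z)|\big)\tr\im\big(G^+_{ee}(z)+G^-_{ee}(z)\big)\Big]\to0\qquad\text{in }L^1(I),
\]
where $I=[-2+\theta,2-\theta]$. Since $|\hat X|^2\le C\tr\im\hat X$ on $I$, the second limit of Lemma \ref{lem:sparse} also holds in $L^1$. By the resolvent and Ward identities, $\hat X(z)-\hat X(E)$ has trace norm at most $C\alpha\rho_*\tr\im(\hat G(z)+\hat G(E))$. Thus
\begin{equation}\label{atz}
\limsup\int_I\dd E\,\bigg|\frac{\E\tr(f\sfn\hat G(z)f\sfn\hat G(z)^*)}{\rho_*\sum_xf(x)^2}-\mathfrak d\bigg|\le C\alpha.
\end{equation}

We now replace $\sfn$ by $\bar\sfn=\E\sfn$. Constants may depend on $\alpha$. We use the Ward bounds
\[
\rho_*|P_eG^\pm|^2+\rho_*|G^\pm P_e^*|^2\le C\tr\im G^\pm_{ee},\qquad\hat G\sfn\hat G^*\le C\im\hat G.
\]
For each explicit factor $\sfn$ in \eqref{atz}, write $\E[\mathbf 1_\cM(e)F(\hat G)]=\rho_*\E F(G^+)$ and apply \eqref{palm}. The term in which both factors contain $e$ is bounded using $\lambda^2|G^+_{ee}|^2\le C\tr\im G^+_{ee}$; it tends to zero in measure, hence in $L^1(I)$. The other errors in the trace are $O(\rho_*|Q|\Xi)$.

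Next let $G^0=(H_Q-z-m(z)\bar\sfn)^{-1}$, and let $\E'$ be the expectation over $\cM$. Then
\[
\E'\hat G-G^0=m(z)\rho_*(1-\rho_*)\lambda^2\sum_e\E'\big[(G^+-G^-)P_e^*\big]P_eG^0.
\]
The Efron--Stein inequality gives
\[
\E'|\hat G-\E'\hat G|^2\le C\rho_*\lambda^4\sum_e\E'|G^+P_e^*|^2|P_eG^-|^2.
\]
Each site lies in at most $M$ edges. So \eqref{palm} and the Ward bounds give $\rho_*\E|\hat G-G^0|^2\le C|Q|\Xi$. Hence \eqref{atz} holds with $\bar\sfn$ and $G^0$ in place of $\sfn$ and $\hat G$.

Away from $\partial Q$ we have $\bar\sfn=\rho_*$. So $G^0$ differs from the restriction of $(H-z-\rho_*m(z))^{-1}$ by a matrix of rank $o(\rho_*|Q|)$ and norm $O(1/\rho_*)$. Now use translation invariance. The resolvent on $\Z^d$ decays on the scale $\sqrt M/\rho_*\ll L_*$, and on that scale
\[
\sum_yf(y)f(x+y)=\big(\cos(\sqrt{\rho_*}\,\vartheta\cdot x)+o(1)\big)\sum_yf(y)^2.
\]
Finally, replacing $z+\rho_*m(z)$ by $E+\rho_*m(E)$ changes each column of the resolvent by a relative amount $O(\alpha)$, with a constant independent of $\alpha$. Let $\alpha\to0$ and then $\theta\to0$.
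\end{proof}

\subsection{From the resolvent to the time evolution}

We return to the original unit of length.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\|H\|\le C\sqrt M$, the power series of the exponential shows that the particle stays within distance $C\tau W^{1+d/2}=o(N)$, up to an error $o(1)$. So we may take $N=\infty$.

Fix $\vartheta\ne0$ and $a>0$. Put $\eta=a/\tau$, $k=\vartheta/(W\sqrt\tau)$ and $\varsigma=|\vartheta|^2/(2d+4)$. Near each $E_0\in(-2,2)$, apply Proposition \ref{prop:res} with $\rho_*=\eta/\im m(E_0)$. Then
\[
E+\rho_*m(E)=(1-\rho_*/2)E+\ii\eta\big(1+O(|E-E_0|)\big).
\]
Using finer and finer partitions of $(-2,2)$, we find that
\begin{equation}\label{laplace}
\eta\sum_x\E|(H-E-\ii\eta)^{-1}_{x0}|^2\cos(k\cdot x)\longrightarrow\frac{a\im m(E)}{a+\varsigma\im m(E)}
\end{equation}
in measure on $(-2,2)$. The left side is bounded by $\E\im(H-E-\ii\eta)^{-1}_{00}$, whose integral over $\R$ is $\pi=\int\im m$. Letting $\vartheta\to0$, we see that this bound tends to $\im m$ in $L^1(\R)$. Hence \eqref{laplace} holds in $L^1(\R)$.

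Let $\phi(T)=\sum_x\varrho(\tau T,x)e^{\ii k\cdot x}$, which is real by reflection symmetry. By Plancherel's theorem and \eqref{laplace},
\[
\int_0^\infty e^{-aT}\phi(T)\,\dd T\to\int_0^\infty e^{-aT}\phi_\infty(T)\,\dd T,\qquad\phi_\infty(T)=\frac1\pi\int_{-2}^2\im m(E)\,e^{-|T|\varsigma\im m(E)}\,\dd E.
\]
Let $\mathsf X$ be the position operator and $O_T=e^{\ii\tau TH/2}e^{\ii k\cdot\mathsf X}e^{-\ii\tau TH/2}$. The functional $\E\langle\delta_0,\cdot\,\delta_0\rangle$ is a trace on translation covariant operators. So $\phi(T-T')=\E\langle\delta_0,O_TO_{T'}^*\delta_0\rangle$, and $\phi$ is positive definite.

Thus $\phi$ and $\phi_\infty$ are characteristic functions of probability measures. We have just shown that their Stieltjes transforms converge on the imaginary axis. The measures therefore converge weakly, and $\phi\to\phi_\infty$ locally uniformly in $T$. The substitution $u=\im m(E)=\sqrt{1-E^2/4}$ identifies $\phi_\infty(T)$ with the Fourier transform of $\mathcal L(T,\cdot)$ at $\vartheta$. L\'evy's continuity theorem, applied along convergent sequences of $T$, completes the proof.
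\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:deloc}]
It is shown in \cite[Section 10]{EK1}, using only translation invariance, that for all $t$ and all $\zeta>0$,
\[
1-N^{-d}\,\E|\mathfrak A_{\eps,\ell}|\ge\frac1{1+\zeta}\sum_{|x|\ge\ell}\varrho(t,x)-\frac\eps\zeta.
\]
Take $t=\tau=\ell^2$ and $\zeta=\sqrt\eps$. Since $\ell=o(W\sqrt\tau)$, the sum tends to $1$ by Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDH} Black, A., Drogin, R., Hern\'andez, F.: \emph{Self-consistent equations and quantum diffusion for the Anderson model.} arXiv:2506.06468.

\bibitem{DYYY3} Dubova, S., Yang, F., Yau, H.-T., Yin, J.: \emph{Delocalization of non-mean-field random matrices in dimensions $d\ge3$.} arXiv:2507.20274.

\bibitem{DYYY2} Dubova, S., Yang, K., Yau, H.-T., Yin, J.: \emph{Delocalization of two-dimensional random band matrices.} arXiv:2503.07606.

\bibitem{EK1} Erd\H os, L., Knowles, A.: \emph{Quantum diffusion and eigenfunction delocalization in a random band matrix model.} arXiv:1002.1695.

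\bibitem{EK2} Erd\H os, L., Knowles, A.: \emph{Quantum diffusion and delocalization for band matrices with general distribution.} arXiv:1005.1838.

\bibitem{EKYY} Erd\H os, L., Knowles, A., Yau, H.-T., Yin, J.: \emph{Delocalization and diffusion profile for random band matrices.} arXiv:1205.5669.

\bibitem{ER} Erd\H os, L., Riabov, V.: \emph{The zigzag strategy for random band matrices.} arXiv:2506.06441.

\bibitem{FS} Fr\"ohlich, J., Spencer, T.: \emph{Absence of diffusion in the Anderson tight binding model for large disorder or low energy.} Commun.\ Math.\ Phys.\ \textbf{88}, 151--184 (1983).

\bibitem{Gao} Gao, Y.: \emph{Quantum diffusion at fixed weak disorder in the three-dimensional Anderson model.} arXiv:2612.44282.

\bibitem{Kob} Kobayashi, S.: \emph{Hyperbolic Complex Spaces.} Springer, 1998.

\bibitem{KS} Kyng, R., Sachdeva, S.: \emph{Approximate Gaussian elimination for Laplacians: fast, sparse, and simple.} Proceedings of FOCS 2016.

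\bibitem{LY} Lai, X., Yang, F.: \emph{Localization lengths for two-dimensional random band matrices: exponential lower bounds.} arXiv:2609.24426.

\bibitem{OAI} OpenAI: \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three.} Preprint, github.com/openai/math (2026).

\bibitem{Sch} Schenker, J.: \emph{Eigenvector localization for random band matrices with power law band width.} Commun.\ Math.\ Phys.\ \textbf{290}, 1065--1097 (2009).

\bibitem{SW} von Soosten, P., Warzel, S.: \emph{Random characteristics for Wigner matrices.} Electron.\ Commun.\ Probab.\ \textbf{24} (2019).

\bibitem{Sov} Soven, P.: \emph{Coherent-potential model of substitutional disordered alloys.} Phys.\ Rev.\ \textbf{156}, 809--813 (1967).

\bibitem{Tro} Tropp, J.A.: \emph{Freedman's inequality for matrix martingales.} Electron.\ Commun.\ Probab.\ \textbf{16}, 262--270 (2011).

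\bibitem{YYY} Yang, F., Yau, H.-T., Yin, J.: \emph{Delocalization and quantum diffusion of random band matrices in high dimensions I: self-energy renormalization.} arXiv:2104.12048.

\bibitem{YY} Yau, H.-T., Yin, J.: \emph{Delocalization of one-dimensional random band matrices.} arXiv:2501.01718.

\end{thebibliography}
\end{document}
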